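# Purely absolutely continuous edge spectrum for honeycomb interfaces in every direction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study honeycomb Schrödinger operators with a weak, slowly varying domain wall along an arbitrary line. For analytic walls, the edge spectrum is purely absolutely continuous for every direction, whether rational, Diophantine or Liouville, with a smallness threshold independent of the direction. It is carried by extended edge states, and transport along the edge is ballistic. This holds with or without time-reversal symmetry and for any number of channels. The main tool is a theorem on quasiperiodic linear systems of arbitrary dimension. It also gives purely absolutely continuous spectrum, at all phases, for long-range quasiperiodic operators with small potential, which answers a question of Wang, Xu and Zhou.

## 1. Introduction

### 1.1 The model

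Let $\Lambda$ be the equilateral lattice and $\Lambda^*=\{k:k\cdot\Lambda\subset2\pi\mathbb Z\}$. Let $D=-i\nabla$ and $H_0=-\Delta+V$, where $V$ is a smooth honeycomb potential.

**(H1)** $H_0$ has Dirac points $(\pm\xi_\star,E_\star)$ in the sense of [D, Definition 2], with slope $\nu$. The energy $E_\star$ is a Bloch eigenvalue at no other quasimomentum modulo $\Lambda^*$.

This is the no-fold condition of [DW, AW]. It holds in the strong binding regime [FLW2]. Let $(\phi_1,\phi_2)$ be a Dirac eigenbasis at $\xi_\star$. For smooth $\Lambda$-periodic functions $a_{\alpha\beta}=\overline{a_{\beta\alpha}}$, put
$$W[g]=\sum_{|\alpha|,|\beta|\le1}D^\alpha g\,a_{\alpha\beta}D^\beta,\qquad W=W[1].$$

**(H2)** We have $\vartheta:=|\langle\phi_1,W\phi_1\rangle|\ne0$. Either $W$ commutes with complex conjugation and anticommutes with $x\mapsto-x$ (the *valley case*), or the reverse holds (the *chiral case*).

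The valley case contains the odd potentials of [FLW1, D]. The chiral case contains the model of [AW] and symmetrized magnetic perturbations.

Let $e$ be a unit vector and $n$ its rotation by $\pi/2$. Let $\kappa$ be real and smooth, with bounded derivatives and $\kappa(\pm\infty)=\pm1$. The edge operator is
$$H=H_0+\delta\,W[\kappa(\delta\,n\cdot x-T_0)]\quad\text{on }L^2(\mathbb R^2),\qquad T_0\in\mathbb R.$$
The bulk operators $H_0\pm\delta W$ have a gap of half-width $\delta\vartheta+o(\delta)$ about $E_\star$. We fix any $\vartheta'\in(0,\vartheta)$ and set $I_\delta=[E_\star-\delta\vartheta',E_\star+\delta\vartheta']$.

### 1.2 Previous results

Fefferman, Lee-Thorp and Weinstein [FLW1] constructed edge states for rational edges. Drouot [D] and Drouot–Weinstein [DW] characterized all of them. These works use Floquet theory along a fixed rational edge.

For irrational edges, Amenoagbadji and Weinstein [AW] ask for the nature of the states near $E_\star$. In the chiral case they prove a resolvent expansion, and announce a construction of quasiperiodic edge states at a dense set of energies for Diophantine directions. In related models, topological arguments give gap filling [G], or an absolutely continuous component when a bulk index is nonzero [BW, BY]. These arguments do not exclude singular spectrum. In the valley case the bulk index vanishes, and counterpropagating channels are coupled.

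### 1.3 New results

**Theorem 1.** Assume (H1), (H2), and one of the following.

- **(A)** $\kappa$ extends to a bounded holomorphic function on a strip (for example $\kappa=\tanh$), and $e$ is arbitrary.
- **(S)** $|k\cdot e|\ge c_0|k|^{-\tau}$ for all $k\in\Lambda^*\setminus0$.

There is $\delta_0>0$ such that the following hold for $0<\delta<\delta_0$. It does not depend on $T_0$ or $e$, except through $c_0,\tau$ under (S).

**(a)** The spectrum of $H$ in $I_\delta$ is purely absolutely continuous.

**(b)** For a.e. $E\in I_\delta$ there are finitely many independent solutions $u_1,\dots,u_{r(E)}$ of $Hu=Eu$ such that, for some $C,c,R>0$,
$$|u_j(x)|\le Ce^{-c\delta|n\cdot x|},\qquad \inf_{s\in\mathbb R}\|u_j\|_{L^2(B(se,R))}>0 .$$
They are complete: the spectral measure of any compactly supported $f\in L^2$ has density $\sum_j|\langle u_j,f\rangle|^2$ on $I_\delta$.

**(c)** In the chiral case $r(E)\ge2$ for a.e. $E\in I_\delta$. In the valley case $r(E)\geq2$ outside a set of measure $O(e^{-c/\delta})$ under (A), and $O(\delta^\infty)$ under (S).

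**(d)** Every $\psi\in\operatorname{Ran}1_{I_\delta}(H)$ travels ballistically:
$$\lim_{v\downarrow0}\ \limsup_{t\to\infty}\ \frac1t\int_0^t\big\|1_{\{|e\cdot x|\le vt\}}\,e^{-it'H}\psi\big\|^2dt'=0 .$$

**(e)** Assume (S) and the valley case. Suppose the transverse Dirac operator $\mathcal D_\perp$ of §5.1 has no nonzero eigenvalue in $[-\vartheta',\vartheta']$, as is true for small $\vartheta'$. Then for a.e. $E$ the $u_j$ are combinations of at most two Bloch edge states $e^{i\lambda e\cdot x}\Psi(x,n\cdot x)$. Here $\lambda\in\mathbb R$, and $\Psi$ is continuous and periodic in its first argument under a sublattice of $\Lambda$.

We do not decide whether small gaps actually open in the valley case. We also do not claim the Bloch form in the chiral case.

The second result concerns the operators
$$(L_\theta u)(j)=\sum_{k\in\mathbb Z}w_ku(j+k)+\varepsilon v(\theta+j\alpha)u(j)\quad\text{on }\ell^2(\mathbb Z).$$
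Here $w(\xi)=\sum w_ke^{ik\xi}$ is real-valued, analytic and nonconstant, $v$ is real-valued, and $\theta,\alpha\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$.

**Theorem 2.** The operator $L_\theta$ has purely absolutely continuous spectrum for every $\theta$ in each of the following cases.

1. $d=1$, $v$ is analytic, $\alpha$ is arbitrary, and $|\varepsilon|<\varepsilon_0(w,v)$.
2. $d\ge1$, $v$ is smooth, $\alpha$ is Diophantine, and $|\varepsilon|<\varepsilon_0(w,v,\alpha)$.

For nearest-neighbour operators, results of this kind are due to Eliasson [E] (in the continuum analogue) and Avila [A]. Wang, Xu and Zhou [WXZ] treat Diophantine $\alpha$. For finite range they prove purity for almost every phase, and for every phase when the centre bundle is two-dimensional. They state the all-phase problem in higher dimension as open. For infinite range they prove that absolutely continuous spectrum exists, but not its purity.

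Aubry duality preserves the density of states. So Theorem 2 also shows that $\Delta+\lambda w(x+j\alpha)$ has an absolutely continuous integrated density of states for $\lambda>\lambda_0(w)$ and *every* irrational $\alpha/2\pi$. This was proved in [LWYZ] for Diophantine $\alpha$, with a threshold depending on $\alpha$.

### 1.4 Method

We reduce the eigenvalue equation exactly to a finite system of ordinary differential equations along the edge. This is in the spirit of spatial dynamics [K] and of the centre bundles of [LWYZ]. We then conjugate the system close to constants. Here we follow Eliasson [E] and, for Liouville frequencies, the combination of KAM and Floquet theory due to Hou and You [HY].

The spectral argument uses Borel–Cantelli, as in [A]. The new point is to follow the stable projection at complex energies instead of the growth of solutions at real energies. Only resonances between a stable and an unstable exponent affect this projection. The difference of two such exponents has positive real part. A positive harmonic function therefore controls the resonant energies, and no nondegeneracy assumption is needed.

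## 2. Quasiperiodic systems of arbitrary dimension

### 2.1 The stable projection

Let $A(s)$ be a bounded continuous $m\times m$ matrix function with propagator $\Phi(s,s')$. Suppose $\mathcal M=\partial_s-A:H^1\to L^2$ is invertible. Let $\mathcal E^\pm(s)$ consist of the values at $s$ of solutions that are square integrable at $\pm\infty$. These spaces intersect trivially.

If $b$ has compact support, then $\mathcal M^{-1}b$ is such a solution on each side of the support. Hence $\int\Phi(s,s')b(s')ds'\in\mathcal E^+(s)+\mathcal E^-(s)$. Taking $b=1_{[s-1,s]}\Phi(\cdot,s)v$ shows that this sum is $\mathbb C^m$.

Let $\Pi(s)$ be the *stable projection*, onto $\mathcal E^+(s)$ along $\mathcal E^-(s)$. Variation of constants gives
$$(\mathcal M^{-1}b)(s)=\Pi(s)\int_{\mathbb R}\Phi(s,s')b(s')ds'-\int_s^\infty\Phi(s,s')b(s')ds'. \tag{2.1}$$
By truncation, this holds for all $b\in L^2$ for which the integrals converge absolutely. In particular,
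$$\Pi(s)v=\mathcal M^{-1}\big(1_{[s-1,s]}\Phi(\cdot,s)v\big)(s). \tag{2.2}$$

Suppose $C_0\ge1\ge y$, $\|A\|_\infty\le2C_0$, $\|\mathcal M^{-1}\|_{L^2\to L^2}\le C_0/y$, and $\|\tilde A-A\|_\infty\le y/(2C_0)$. Then $\partial_s-\tilde A$ is invertible. By (2.2) and the resolvent identity,
$$\|\tilde\Pi-\Pi\|_\infty\lesssim y^{-2}\|\tilde A-A\|_\infty . \tag{2.3}$$

### 2.2 Statement

Write $Y=(s,Y')\in\mathbb R\times\mathbb R^d$, $k=(k_\parallel,k_\perp)$, and $\partial=\partial_s$. Let $\Xi\subset\mathbb R^{1+d}$ be a lattice whose nonzero vectors have length at least $1$. "Periodic" means having frequencies in $\Xi$. For $F=\sum_{k\in\Xi}F_k(z)e^{ik\cdot Y}$, holomorphic in $z$ on a disc $\mathsf D$, we use the Banach algebra norm
$$\|F\|_{\mathsf D,h}=\sum_k e^{h|k|}\sup_{\mathsf D}\|F_k\| .$$

Consider $A(z,Y)=A_0(z)+F_0(z,Y)$, holomorphic in $z\in\mathbb D=\mathsf D(0,2)$, with $\|A_0\|\le C_0$. Put $\mathcal M_z=\partial-A(z,s,0)$ and assume
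$$|\operatorname{Im}z|\,\|a\|_{L^2}\le C_0\|\mathcal M_za\|_{L^2}\qquad(a\in H^1,\ z\in\mathbb D). \tag{2.4}$$

**Theorem 3.** There are $Q=Q(m,d,\tau)$ and $K_*=K_*(m,d,C_0,c_0,\tau)$ with the following property. Let $K_0\ge K_*$ and assume one of:

- **(A′)** $d=1$ and $\|F_0\|_{\mathbb D,1/K_0}\le K_0^{-Q-1}$ (here $c_0,\tau$ play no role);
- **(S′)** $|k_\parallel|\ge c_0|k|^{-\tau}$ on $\Xi\setminus0$, and $\sum_k(1+|k|)^{Q(Q+4)}\sup_{\mathbb D}\|F_{0,k}\|\le K_0^{-Q-1}$.

Then $\mathcal M_z$ is invertible for nonreal $z$, and its stable projection $\Pi(z,s)$ has these properties.

1. Let $\mu$ be a finite positive measure with $\operatorname{Im}\int\frac{d\mu(x)}{x-z}\le C_\mu(1+\|\Pi(z,0)\|)$ for $|\operatorname{Re}z|\le1$ and $0<\operatorname{Im}z\le1$. Then $\mu$ is absolutely continuous on $[-1,1]$.
2. For a.e. $E\in[-1,1]$, the limits $\Pi(E\pm i0,s)$ exist uniformly in $s$ and are almost periodic.
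3. Put $y_0=K_0^{-Q/4}$. For $|\operatorname{Im}z|\ge y_0$, the matrix $A_0(z)$ has no imaginary eigenvalue; let $\pi^0(z)$ be its stable projection. Outside a set of $E\in[-1,1]$ of measure at most $4/K_0$, we have $\|\Pi(E\pm i0,s)-\pi^0(E\pm iy_0)\|\le1/K_0$.
4. Assume (S′), $m=2$ and $\operatorname{rank}\Pi=1$. For a.e. $E$, the equation $\mathcal M_Ea=0$ has a basis of solutions $e^{i\lambda_js}v_j(s,0)$. Here $\lambda_j\in\mathbb C$, and $v_1,v_2$ are continuous, periodic and pointwise independent.

By (2.4), $\partial-A_0(z)$ is bounded below by $|\operatorname{Im}z|/(2C_0)$ when $|\operatorname{Im}z|\ge y_0$. By the Fourier transform, $A_0(z)$ then has no imaginary eigenvalue and $\partial-A_0(z)$ is invertible. Hence $\mathcal M_{\pm i}$ are invertible. The method of continuity and (2.4) extend this to all nonreal $z$.

The substitution $z\mapsto-z$ lets us consider only $\operatorname{Im}z>0$ from now on.

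**Conventions.** In the rest of §2, $C$ and $C_1$ depend only on $m,d$. We choose $P\ge8$ large in terms of $m,d,\tau$, then $Q$ large in terms of $P$. Finally we take $K_*$ large enough to absorb multiplicative constants. We say that $B$ conjugates $A$ to $A'$ if $\partial B=AB-BA'$.

We often use the following consequence of the determinant formula for singular values. If $M$ is $m\times m$, $\|M\|\le R$ and $\rho\le1\le R$, then
$$\operatorname{dist}(\lambda,\operatorname{spec}M)\ge\rho\ \Longrightarrow\ \|(\lambda-M)^{-1}\|\le(3R/\rho)^m. \tag{2.5}$$

### 2.3 Scales

Given $K=K_n$, put $\eta=K^{-P}$ and $y_n=K^{-Q/4}$. Define $N$ and $K_+=K_{n+1}$ as follows.

*Case I:* $|k_\parallel|>4m\eta$ for all $0<|k|\le3mK^2$. Set $p=0$, $N=K^2$ and $K_+=K^Q$. Under (S′) this case always occurs, provided $P\ge2\tau+1$.

*Case II:* otherwise. Then $d=1$, and there is a primitive $p\in\Xi$ with $|p|\le3mK^2$ and $\omega:=|p_\parallel|\le4m\eta$. If $\omega>0$, set
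$$N=K^{-P/2}/\omega\ \ge K^{P/2}/(4m),\qquad K_+=\exp(N/K^2).$$
If $\omega=0$, choose $K_+\ge K^Q$ as in Remark 7 below, and set $N=K^2\log K_+$.

In all cases,
$$K_+\ge\max(K^Q,N),\qquad e^{-N/(2K)}\le K_+^{-Q-4}. \tag{2.6}$$

**Lemma 4.** (i) If $|k|\le3mN$ and $|k_\parallel|\le4m\eta$, then $k\in\mathbb Zp$.

(ii) There is a set $\mathcal Z\subset[-3K,3K]$ with at most $K^C$ points such that $\operatorname{dist}(k_\parallel,\mathcal Z)\le2K^{-P/2}$ whenever $|k|\le N$ and $|k_\parallel|\le3K$.

*Proof.* Case I is immediate. In Case II, $\det(k,p)$ is an integer multiple of the covolume of $\Xi$, which is at least $\sqrt3/2$. Also $|\det(k,p)|\le|k_\parallel||p|+|k|\omega$.

In (i) this bound is less than $1/2$, so the determinant vanishes. In (ii) the determinant takes at most $CK^3$ values. Two vectors with the same value differ by $jp$ with $|j|\le2N$. Their first components therefore differ by at most $2N\omega\le2K^{-P/2}$. ∎

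### 2.4 Almost reducibility

**Lemma 5.** On $\mathsf D=\mathsf D(E,1/K)$, let $\hat A(z)$ be holomorphic and independent of $Y$, with $\|\hat A\|\le K$. Let $\|F\|_{\mathsf D,1/K}\le K^{-Q}$ and $|z_0-E|<1/(2K)$. Partition $\operatorname{spec}\hat A(z_0)$ into groups $\Sigma_a$ at mutual distance at least $\eta$. Call $(a,b,k)$ *resonant* if $\operatorname{dist}(ik_\parallel,\Sigma_a-\Sigma_b)<\eta$. Then the following hold on $\mathsf D'=\mathsf D(z_0,K^{-C_1P})$.

- The Riesz projections $\pi_a(z)$ of $\hat A(z)$ for the $\eta/4$-neighbourhoods of the $\Sigma_a$ are holomorphic, sum to $1$, and have norm at most $K^{CP}$.
- There are $X,F'$ with $\|X\|_{\mathsf D',1/K},\|F'\|_{\mathsf D',1/K}\le K^{-Q/2}$ such that $1+X$ conjugates $\hat A+F$ to $\hat A+F'$, and $\pi_aF'_k\pi_b=0$ unless $(a,b,k)$ is resonant.

*Proof.* Let $\mathcal C_a$ be the boundary of the $\eta/4$-neighbourhood of $\Sigma_a$. By (2.5), the resolvent of $\hat A(z_0)$ on $\mathcal C_a$ is at most $K^{CP}$. By Cauchy's estimate such a bound persists on $\mathsf D'$. This proves the first claim.

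Let $\mathcal P$ retain the nonresonant blocks $\pi_aZ_k\pi_be^{ik\cdot Y}$ of a function $Z$. On such a block, $\partial-[\hat A,\cdot]$ has the inverse
$$Z_k\mapsto\frac1{(2\pi i)^2}\oint_{\mathcal C_a}\oint_{\mathcal C_b}\frac{(\lambda-\hat A)^{-1}Z_k(\lambda'-\hat A)^{-1}}{ik_\parallel-\lambda+\lambda'}\,d\lambda'\,d\lambda .$$
This defines $\mathcal G$ with $(\partial-[\hat A,\cdot])\mathcal G=\mathcal P$ and $\|\mathcal G\|,\|\mathcal P\|\le K^{CP}$. The map
$$Z\mapsto F+F\,\mathcal GZ-(\mathcal GZ)(1-\mathcal P)Z$$
is a contraction of the ball of radius $2K^{-Q}$. At its fixed point, put $X=\mathcal GZ$ and $F'=(1-\mathcal P)Z$. Then $\partial X-[\hat A,X]+F'=F+FX-XF'$, which is the conjugation equation. ∎

Put $A^{(n)}=A$ under (A′). Under (S′), let $A^{(n)}$ be the truncation of $A$ to $|k|\le K_n$. In both cases $\|A-A^{(n)}\|_{\mathbb D,0}\le K_{n+1}^{-Q-4}$.

**Proposition 6.** Let $n\geq0$, $K=K_n$ and $E\in[-1,1]$. On $\mathsf D=\mathsf D(E,1/K)$ there is $B$ conjugating $A^{(n)}$ to $\hat A(z)+F$, with
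$$\|B^{\pm1}\|_{\mathsf D,1/K}\le K,\qquad\|\hat A\|\le K,\qquad\|F\|_{\mathsf D,1/K}\le K^{-Q}.$$
Moreover $\hat A$ is a polynomial in $z$ of degree at most $K$. (If $\omega=0$ occurs, see Remark 7.)

*Proof.* It suffices to obtain half of these bounds on $\mathsf D(E,2/K)$, with $\hat A$ holomorphic. We can then move the tail of its Taylor series into $F$. For $n=0$ take $B=1$. We now pass from $K$ to $K_+$.

*Step 1: elimination.* Apply Lemma 5 with $z_0=E$, grouping eigenvalues that are joined by chains with steps shorter than $\eta$. By (2.6), the modes $|k|>N$ of $F'$ have norm at most $K_+^{-Q-4}$ at width $1/(2K)$. Set them aside.

*Step 2: shifting resonances.* Join two groups $a,b$ if $(a,b,k)$ is resonant for some $|k|\le N$. In each connected component choose one eigenvalue, and call it $\lambda_a$ for every group $a$ of the component. Following a spanning tree gives $k_a\in\Xi$ with
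$$|k_a|\le mN,\qquad|\lambda-i(k_a)_\parallel-\lambda_a|\le m\eta\quad(\lambda\in\Sigma_a).$$
If $(a,b,k)$ is resonant and $|k|\le N$, Lemma 4(i) gives $k-k_a+k_b\in\mathbb Zp$. Hence $G=\sum_ae^{ik_a\cdot Y}\pi_a$ conjugates the truncated system to
$$\Theta+A_1+F_1,\qquad \Theta=\sum_a\lambda_a\pi_a,\qquad F_1=\sum_{|j|\le3mN}F_{1,j}\,e^{ijp\cdot Y}.$$
Here $A_1=\hat A-\Theta-\sum_ai(k_a)_\parallel\pi_a$ has norm at most $K^{CP}$ and spectral radius at most $2m\eta$. The matrix $\Theta$ commutes with $A_1$ and $F_1$. Also $\sum_j\|F_{1,j}\|\le K^{-Q/3}$ and $\|G^{\pm1}\|_{\mathsf D',1/K_+}\le K^{CP}$.

In Case I this system is constant, and we put $B_1=1$.

*Step 3: Floquet reduction in Case II.* Put $x=p\cdot Y/p_\parallel$, so that $\partial x=1$. As a function of $x$, $F_1$ has period $L=2\pi/\omega$. It is bounded by $2K^{-Q/3}$ on $|\operatorname{Im}x|\le1$.

Cauchy's formula on $|\lambda|=3m\eta$ and (2.5) give $\|e^{xA_1}\|\le K^{CP}e^{3m\eta|x|}$. Let $\Phi_1$ be the fundamental solution of $A_1+F_1$. By Gronwall's inequality, for $|\operatorname{Im}x|\le1$ and $|x|\le2L$,
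$$\|\Phi_1(x)^{\pm1}\|\le K^{CP}e^{4m\eta|x|}\le K^{CP}e^{CNK^{-P/2}}\le R:=e^{N/K^3}=K_+^{1/K}.$$

At $z=E$, the eigenvalues of $\Phi_1(L)$ have moduli in $[1/R,R]$. Some ray from $0$ makes an angle of at least $\pi/m$ with all of them. Cut the logarithm along this ray. By (2.5) and the Cauchy integral, $\Omega=L^{-1}\log\Phi_1(L)$ is holomorphic on $\mathsf D(E,R^{-C})$. There $\|\Omega\|\le R^C$, and $\|e^{x\Omega}\|\le R^C$ for $|x|\le2L$.

The function $B_1=\Phi_1(x)e^{-x\Omega}$ is $L$-periodic and commutes with $\Theta$. It conjugates the system to the constant $\Theta+\Omega$. The coefficients of $e^{ijp\cdot Y}$ in $B_1^{\pm1}$ are at most $R^Ce^{-\omega|j|}$.

We have $K_+\ge\exp(N^{1/3})$ and $1/\omega\le4mN^2$. So each of $R^C$, $|p|$ and $1/\omega$ is at most $K_+^{1/10}$. It follows that $B_1^{\pm1}$ have norm at most $K_+^{1/2}$ at width $1/K_+$.

*Step 4: the new error.* Put $B_+=B(1+X)GB_1$. On $\mathsf D(E,2/K_+)$, both $B_+^{\pm1}$ and the new constant have norm at most $K_+/2$. The new error comes from the modes set aside and from $A^{(n+1)}-A^{(n)}$. Its norm is at most $4K_+^2K_+^{-Q-4}$. ∎

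**Remark 7 (rational frequencies).** If $\omega=0$ at stage $n$, then $A(z,s,0)$ is periodic in $s$. Floquet's theorem, as in Step 3, conjugates it exactly to a constant, holomorphically near each $E$. By compactness, the radii and bounds are uniform in $E\in[-1,1]$.

Choose $K_{n+1}$ large in terms of these bounds. At every later stage put $K_+=K^Q$, $N=K^2$ and $\mathcal Z=\{0\}$. Proposition 6 then holds on the line $Y'=0$, with sup norms for $B^{\pm1}$ and with $F$ independent of $Y$. This is all that is used below, since only $k=0$ occurs in Lemma 5.

In all cases, on the line $Y'=0$, $B$ conjugates $A$ to $\hat A+\tilde F$ with $\|\tilde F\|_\infty\le2K^{-Q}$. Hence (2.4) and Plancherel's theorem give
$$\|(i\xi-\hat A(z))^{-1}\|\le K^3/\operatorname{Im}z\qquad(\xi\in\mathbb R,\ z\in\mathsf D,\ \operatorname{Im}z\ge y_n/2). \tag{2.7}$$

### 2.5 A Hölder bound at each scale

**Lemma 8.** Let $\beta=1/(2m+1)$, and let $\mu$ be as in Theorem 3(1). For every interval $J\subset[-1,1]$,
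$$\mu(J)\lesssim_\mu K_n^C(|J|+y_n)^\beta .$$

*Proof.* Let $z=E+iy$ with $y_n\le y<1/K$. Take $\|b\|_{L^2}=1$ and $a=B^{-1}\mathcal M_z^{-1}b$. Then $\|a\|_{L^2}\le C_0K/y$ and $\|(\partial-\hat A)a\|_{L^2}\le2K$.

We estimate the $L^1$ norm of the Fourier transform of $a$ by Cauchy–Schwarz. The set $\{\xi:\operatorname{dist}(i\xi,\operatorname{spec}\hat A)\le\rho\}$ has measure at most $2m\rho$. On its complement, $(i\xi-\hat A)^{-1}$ has $L^2$ norm at most $K^C\rho^{-m}$, by (2.5). Thus
$$\|a\|_\infty\le K^C\big(\rho^{1/2}/y+\rho^{-m}\big).$$
Take $\rho=y^{2\beta}$. By (2.2), $\|\Pi(z,0)\|\le K^Cy^{\beta-1}$. Hence $\mu([E-y,E+y])\lesssim_\mu K^Cy^\beta$. For $y\ge1/K$ this last bound is trivial. ∎

### 2.6 Resonant energies

Fix $n$. Cover $[-1,1]$ by at most $10K$ intervals $I_j=\{E\in[-1,1]:|E-E_j|\le1/(8K)\}$. On $I_j$ use the data of Proposition 6 centred at $E_j$.

By (2.7), for $\operatorname{Im}z\ge y_n/2$ the spectrum of $\hat A(z)$ splits into $\Sigma_s(z)$ in the left half-plane and $\Sigma_u(z)$ in the right half-plane. Let $\mathcal B_n$ be the set of $E$ such that, for some $j$ with $E\in I_j$,
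$$|\lambda_u-\lambda_s-i\zeta|<K^{-P/3}$$
for some $\zeta\in\mathcal Z$, $\lambda_s\in\Sigma_s(E+iy_n)$ and $\lambda_u\in\Sigma_u(E+iy_n)$.

**Lemma 9.** $|\mathcal B_n|\le1/K_n$ and $\mu(\mathcal B_n)\lesssim_\mu1/K_n$.

*Proof.* There are at most $K^C$ pairs $(j,\zeta)$; fix one. We may assume that both groups of eigenvalues are nonempty. Let $\mathcal B\subset I_j$ be the corresponding set, with $K^{-P/3}$ replaced by a number $\rho\in[K^{-P/3},2K^{-P/3}]$ chosen below.

*The measure of $\mathcal B$.* Each number $\lambda_u-\lambda_s-i\zeta$ has positive real part. Using principal branches and multiplicities, define
$$f(z)=\prod_{\lambda_s,\lambda_u}(\lambda_u-\lambda_s-i\zeta)^{-1/(2m^2)} .$$
This function is symmetric in each group of eigenvalues, so it is holomorphic. It satisfies $|\arg f|\le\pi/4$.

Thus $\operatorname{Re}f\ge|f|/\sqrt2$ is a positive harmonic function on the closed upper half-disc of radius $1/(2K)$ centred at $E_j+iy_n$. At $z_1=E_j+iy_n+i/(4K)$, (2.7) gives $|f(z_1)|\le K^C$. Harmonic measure from $z_1$ has density at least $cK$ on $I_j+iy_n$. Therefore
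$$\int_{I_j}|f(E+iy_n)|\,dE\le K^C .$$
Every $|\lambda_u-\lambda_s-i\zeta|$ is at most $5K$, so $|f|\ge K^{P/(6m^2)-C}$ on $\mathcal B+iy_n$. Hence $|\mathcal B|\le K^{C-P/(6m^2)}$.

*The components of $\mathcal B$.* Let $\mathsf T(E)=\hat A\otimes1-1\otimes\hat A-i\zeta$, evaluated at $E+iy_n$. Every boundary point of $\mathcal B$ in the interior of $I_j$ is a zero of
$$\det\big(\mathsf T(E)\otimes\overline{\mathsf T(E)}-\rho^2\big).$$
This is a polynomial in the real variable $E$ of degree at most $2m^4K$. It is nonzero for all but finitely many $\rho$, and we choose such a $\rho$.

So $\mathcal B_n$ is covered by $K^C$ intervals, each of length at most $K^{C-P/(6m^2)}$. Since $C$ does not depend on $P$, Lemma 8 finishes the proof for large $P$. ∎

### 2.7 Nonresonant energies

**Lemma 10.** If $E\in[-1,1]\setminus\mathcal B_n$, there is a continuous quasiperiodic function $\Pi_n(s)$ such that
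$$\|\Pi(E+iy,\cdot)-\Pi_n\|_\infty\le K_n^{CP}\,y\qquad(y_{n+1}\le y\le y_n).$$

*Proof.* Put $z_0=E+iy_n$. By Lemma 4(ii), $|\lambda_u-\lambda_s-ik_\parallel|\ge\eta$ for all $|k|\le N$; for $|k_\parallel|>3K$ this is trivial. Apply Lemma 5 to the two groups $\Sigma_s,\Sigma_u$. The disc $\mathsf D'$ contains the segment $E+i[0,y_n]$ in its inner half. The off-diagonal blocks of $F'$ contain only modes $|k|>N$.

Delete these blocks and conjugate back by $B'=B(1+X)$. By (2.6), this gives a system $\tilde A$ on the line with $\|\tilde A-A\|_\infty\le K_+^{-Q}$. The bounded projection
$$\mathsf P(z,s)=B'\pi_s(B')^{-1}$$
maps solutions of this system to solutions.

Let $z=E+iy$ with $y_{n+1}\le y\le y_n$. By (2.3), $\partial-\tilde A$ is invertible and
$$\|\tilde\Pi-\Pi\|_\infty\lesssim K_+^{-Q}y_{n+1}^{-2}=y_{n+1}^2 .$$

We claim that $\tilde\Pi=\mathsf P$. The projection $\mathsf P$ preserves square integrability at both ends, so it commutes with $\tilde\Pi$. Thus $\tilde\Pi(1-\mathsf P)$ and $(1-\tilde\Pi)\mathsf P$ are projections depending continuously on $y$. It suffices to show that they vanish at $y=y_n$.

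At $y=y_n$, the diagonal part of $F'$ has norm at most $K^{CP-Q/2}\ll y_n/K^3$. By (2.7), we can scale it to zero through invertible block-diagonal systems. The ranks of the two projections are constant along this deformation. They vanish for $\hat A$ itself, which proves the claim.

Finally, $\mathsf P$ is holomorphic and bounded by $K^{CP}$ on $\mathsf D'$. Cauchy's estimate gives the lemma with $\Pi_n=\mathsf P(E,\cdot)$. ∎

### 2.8 Proof of Theorem 3

Call $E$ *good* if it lies in only finitely many $\mathcal B_n$. By Lemma 9 and Borel–Cantelli, almost every $E$ is good, both for Lebesgue measure and for $\mu$. If $E\notin\mathcal B_n\cup\mathcal B_{n+1}$, Lemma 10 at $y=y_{n+1}$ gives
$$\|\Pi_{n+1}-\Pi_n\|_\infty\le K_{n+1}^{-Q/5}. \tag{2.8}$$
So for good $E$, $\Pi(E+iy,\cdot)$ converges uniformly to $\lim\Pi_n$ as $y\downarrow0$. This proves (2).

The singular part of $\mu$ is carried by the energies at which the imaginary part of its Borel transform tends to infinity. No good energy has this property, so (1) follows.

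For $E\notin\bigcup_n\mathcal B_n$, sum (2.8), and compare $\Pi(E+iy_0,\cdot)$ with $\pi^0(E+iy_0)$ by (2.3). Since $\sum_n1/K_n\le2/K_0$, this proves (3).

Under (S′) the line is dense in the torus, so (2.8) holds on the torus. For good $E$ and large $n$, the Fourier coefficients of $\Pi_{n+1}-\Pi_n$ are therefore at most
$$\min\big(K_{n+1}^{-Q/5},\ K_{n+1}^{CP}e^{-|k|/K_{n+1}}\big).$$
For large $Q$, the limit $\Pi_\infty$ is thus of class $C^l$ with $l>\tau+d+2$. It satisfies $\partial\Pi_\infty=[A,\Pi_\infty]$.

The range and kernel of $\Pi_n=B'\pi_s(B')^{-1}$ have smooth periodic frames. Applying $\Pi_\infty$ and $1-\Pi_\infty$ to them, for large $n$, gives $C^l$ frames for the range and kernel of $\Pi_\infty$.

In the situation of (4), each frame is a single vector $v$, and $(\partial-A)v=gv$ for a scalar $g\in C^{l-1}$. Let $\langle g\rangle$ be the mean of $g$. By the Diophantine condition, $\partial h=g-\langle g\rangle$ has a continuous periodic solution. Then $e^{-\langle g\rangle s-h}v$ solves the system. ∎

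## 3. From a self-adjoint operator to a system

Let $L$ be self-adjoint on $L^2(\mathbb R^2)$ or $\ell^2(\mathbb Z)$, and let $S$ be the first coordinate. Fix a smooth step function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\chi_j=\chi(S-j)$.

Suppose we have $\gamma_0>0$ and linear maps $\ell_s$ into $\mathbb C^m$, of class $C^1$ in $s$ and possibly depending on $z$. Assume the following, uniformly for $s\in\mathbb R$, $j\in\mathbb Z$ and $z$ in a disc.

- **(C1)** On functions supported in $\{j\le S\le j+1\}$, the maps $\ell_s$ and $\ell_s'=\partial_s\ell_s$ have norm $\lesssim e^{-|s-j|^2/2}$.
- **(C2)** Let $\gamma\in\{\gamma_0,2\gamma_0\}$, $e^{-\gamma|S|}f\in L^2$ and $a\in\mathbb C^m$. The problem $(L-z)u=f$, $\ell_su=a$ has a unique solution $u=\mathcal R_sf+\mathcal U_sa$ in $e^{\gamma\langle S\rangle}\operatorname{Dom}L$. It satisfies $\|e^{-\gamma|S-s|}u\|\lesssim\|e^{-\gamma|S-s|}f\|+|a|$.
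- **(C3)** $\|e^{\gamma_0|S-j|}[L,\chi_j]\,\mathcal U_j\|\lesssim1$.

Define $A(z,s)=\ell_s'\mathcal U_s$. If $(L-z)u=f$ in the class of (C2), then $a(s)=\ell_su$ satisfies
$$a'=Aa+b,\qquad b(s)=\ell_s'\mathcal R_sf. \tag{3.1}$$
The propagator of $A$ is therefore $\Phi(s,s')=\ell_s\mathcal U_{s'}$. It satisfies $\mathcal U_s\Phi(s,s')=\mathcal U_{s'}$ and $\|\Phi(s,s')\|\lesssim e^{\gamma_0|s-s'|}$.

**Lemma 11.** The estimate (2.4) holds. If moreover $\mathcal M_z$ is invertible, $z\notin\mathbb R$ and $e^{2\gamma_0|S|}f\in L^2$, then $\ell_s(L-z)^{-1}f$ equals the right side of (2.1), with $b$ as in (3.1). In particular,
$$|\langle f,(L-z)^{-1}f\rangle|\lesssim_f1+\|\Pi(z,0)\| . \tag{3.2}$$

*Proof.* Let $a\in C_c^\infty$ and $b=\mathcal M_za$. Put $U_j=\mathcal U_ja(j)$. Then
$$U_{j+1}-U_j=\mathcal U_jd_j,\qquad d_j=\int_j^{j+1}\Phi(j,s)b(s)\,ds,\qquad\|d\|_{\ell^2}\lesssim\|b\| .$$
The finite sum $u=\sum_j\chi_j\mathcal U_jd_j$ has bounded support in $S$, because $\sum_j\mathcal U_jd_j=0$. Also $(L-z)u=\sum_j[L,\chi_j]\mathcal U_jd_j$. Self-adjointness, (C3) and Young's inequality give $|\operatorname{Im}z|\,\|u\|\lesssim\|b\|$. Next,
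$$u-U_j=\sum_{l\ge j}\chi_l\,\mathcal U_ld_l-\sum_{l<j}(1-\chi_l)\,\mathcal U_ld_l .$$
So (C1) gives $|\ell_ju-a(j)|\lesssim\sum_le^{-|l-j|}|d_l|$. Hence
$$\|a\|_{L^2}\lesssim\|(a(j))\|_{\ell^2}+\|b\|\lesssim\|u\|+\|b\|,$$
which proves (2.4).

Now let $u=(L-z)^{-1}f$. By (C1), $s\mapsto\ell_su$ is in $L^2$. By (C2) with $\gamma=2\gamma_0$, the source in (3.1) satisfies
$$|b(s')|\lesssim e^{-2\gamma_0|s'-s|}\,\|e^{2\gamma_0|S-s|}f\| . \tag{3.3}$$
Thus (2.1) applies. The identity $u=\mathcal R_0f+\mathcal U_0\ell_0u$ then gives (3.2). ∎

Such $f$ are dense. So whenever $A$ satisfies (A′) or (S′) after an affine change of $z$, Theorem 3 shows that $L$ is purely absolutely continuous on the corresponding interval.

## 4. Proof of Theorem 2

By compactness it suffices to work near a point $z_*$ in the range of $w$. Let $m$ be the number of zeros of $w-z_*$ in $\mathbb T$, with multiplicity. Choose $\gamma_0$ so that $w$ is holomorphic near $|\operatorname{Im}\xi|\le3\gamma_0$ and $w-z_*$ has only real zeros there.

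For $z$ near $z_*$, factor
$$w(\xi)-z=p_z(e^{i\xi})\,q_z(\xi).$$
Here $p_z$ is monic of degree $m$ and holomorphic in $z$, with roots satisfying $\big|\log|\cdot|\big|<\gamma_0/2$. The function $q_z$ does not vanish in the strip.

Convolution with symbol $q_z$ is invertible on $e^{\gamma|j|}\ell^2$ for $\gamma\in\{\gamma_0,2\gamma_0\}$. The factor $p_z$ gives a recursion of order $m$. Thus, at $\varepsilon=0$, $L_\theta-z$ is onto on these spaces. Put $\vec u(j)=(u(j),\dots,u(j+m-1))$. The kernel is described by $\vec u(j)=e^{jA_0(z)}\vec u(0)$, where $A_0(z)$ is a holomorphic logarithm of the companion matrix of $p_z$.

Define
$$\ell_su=\sum_jg(s-j)\,e^{(s-j)A_0(z)}\,\vec u(j),\qquad g(s)=\frac{e^{-s^2}}{\sum_je^{-(s-j)^2}} .$$
This satisfies (C1) and is holomorphic for $s$ in a strip. On the unperturbed kernel, $\ell_su=e^{sA_0(z)}\vec u(0)$. So at $\varepsilon=0$, (C2) holds and $A=A_0(z)$.

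A Neumann series gives (C2) for $L_{\theta+Y'}$ when $\varepsilon$ is small. Property (C3) follows from $|w_k|\lesssim e^{-3\gamma_0|k|}$. The resulting matrix satisfies $A(z,s,Y')=A_0(z)+O(\varepsilon)$, together with each of its derivatives. If $v$ is analytic, this holds on a fixed complex strip in $(s,Y')$. All constants are independent of $\alpha$ and $\theta$.

By translation covariance, $A$ has the periods $(1,-\alpha)$ and $\{0\}\times2\pi\mathbb Z^d$. Its frequencies thus lie in
$$\Xi=\{(2\pi j+k\cdot\alpha,\ k):j\in\mathbb Z,\ k\in\mathbb Z^d\}.$$
Fix a large $K_0$ and then take $\varepsilon$ small. Then (A′) holds in case 1 and (S′) holds in case 2. Lemma 11 and Theorem 3 finish the proof. ∎

## 5. Reduction of the honeycomb operator

Use the coordinates $X=(S,T)=(\delta\,e\cdot x,\ \delta\,n\cdot x-T_0)$ and the measure $dX$. Put $L=(H-E_\star)/\delta$. Let $\mathcal H^2$ be $H^2$ with the norm $\|(1-\Delta_x)u\|$. All estimates in this section are uniform in $\delta$, $e$ and $T_0$.

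### 5.1 The Dirac problem

Let $\Gamma=\{v\in\Lambda:\xi_\star\cdot v\in2\pi\mathbb Z\}$. This sublattice has index three, and $\Gamma^*=\Lambda^*+\mathbb Z\xi_\star$. Consider $H_0(\xi)=(D+\xi)^2+V$ on $L^2(\mathbb R^2/\Gamma)$, with normalized measure. By (H1), $E_\star$ is an eigenvalue only for $\xi\in\Gamma^*$. At $\xi=0$ the eigenspace is the sum of the two *valleys* $\mathcal V_\pm$, the Dirac eigenspaces at $\pm\xi_\star$.

Let $\sigma(\xi)$ and $\sigma_W$ be the compressions of $2\xi\cdot D$ and $W$ to this space. They preserve the valleys. Identify $\mathbb R^2$ with $\mathbb C$. On $\mathcal V_+$, in the basis $(\phi_1,\phi_2)$,
$$\sigma(\xi)=\begin{pmatrix}0&\nu_\star\xi\\ \overline{\nu_\star\xi}&0\end{pmatrix},\quad|\nu_\star|=\nu,\qquad\sigma_W=\pm\vartheta\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
The first formula is [D, Lemma 2.1]. The second holds because $W$ anticommutes with the antiunitary map $u\mapsto\overline{u(-\,\cdot)}$, which exchanges $\phi_1$ and $\phi_2$.

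On $\mathcal V_-$ use the basis $\phi_j(-x)$. Then $\sigma$ changes sign, and $\sigma_W$ changes sign only in the valley case.

After multiplying the basis vectors by phases, we obtain an orthonormal row $\phi$ of four functions in which $\sigma(e),\sigma(n),\sigma_W$ do not depend on $e$. Put
$$\sigma_e=\sigma(e)/\nu,\qquad\mathcal D_\perp=\sigma(n)D_T+\kappa(T)\sigma_W,\qquad\mathcal D=\nu\sigma_eD_S+\mathcal D_\perp .$$
The operator $\mathcal D_\perp$ anticommutes with $\sigma_e$, and its spectrum in $(-\vartheta,\vartheta)$ is discrete. Solving $\mathcal D_\perp\alpha=0$ shows that its kernel is one-dimensional in each valley. There it is spanned by $\exp(-\frac\vartheta\nu\int_0^T\kappa)$ times an eigenvector of $\sigma_e$, with eigenvalue $\epsilon_\pm\in\{1,-1\}$. The sign rules above give $\epsilon_-=-\epsilon_+$ in the valley case and $\epsilon_-=\epsilon_+$ in the chiral case.

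Fix $z_*\in[-\vartheta',\vartheta']$. Let $\mathcal K$ be the spectral subspace of $\mathcal D_\perp$ for $[-|z_*|,|z_*|]$, and let $m=\dim\mathcal K$. On $\mathcal K$-valued functions of $S$,
$$\mathcal D-z=-i\nu\sigma_e\big(\partial_S-A^\flat(z)\big),\qquad A^\flat=\tfrac i\nu\,\sigma_e(z-\mathcal D_\perp),\qquad(A^\flat)^2=\nu^{-2}(\mathcal D_\perp^2-z^2).$$
So $A^\flat(z_*)$ has purely imaginary spectrum. For nonreal $z$, $A^\flat(z)$ has no imaginary eigenvalue.

On each nonzero eigenspace of $\mathcal D_\perp^2$ within a valley, $A^\flat$ is traceless with scalar square. Hence exactly half of its eigenvalues there are stable. On the kernel, $A^\flat=i\epsilon_\pm z/\nu$. Consequently, in the valley $\pm$,
$$(\text{stable dimension for }\operatorname{Im}z>0)-(\text{stable dimension for }\operatorname{Im}z<0)=\epsilon_\pm . \tag{5.1}$$

On $\mathcal K^\perp$-valued functions, $\mathcal D^2=\nu^2D_S^2+\mathcal D_\perp^2\ge(|z_*|+c)^2$ for some $c>0$. So $\mathcal D-z_*$ is invertible there, also with small exponential weights in $S$. On $\mathcal K$-valued functions, we solve the equation by integrating from $S=0$. Thus, for small $\gamma_0$ and $\gamma\in\{\gamma_0,2\gamma_0\}$,
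$$\mathcal D-z_*:e^{\gamma\langle S\rangle}H^1\to e^{\gamma\langle S\rangle}L^2$$
is onto, with kernel $\{e^{SA^\flat(z_*)}v:v\in\mathcal K\}$.

Hermite functions separate tempered distributions. So there is a valley-diagonal $m\times4$ matrix $G$, with entries polynomials times $e^{-|X|^2}$, such that $\ell^\flat\alpha=\int G\alpha\,dX$ is bijective on this kernel. Hence
$$\mathcal T^\flat(z)=(\mathcal D-z,\ \ell^\flat)$$
is invertible for both weights when $|z-z_*|\le2r_0$, with $r_0$ small. For these $z$ the kernel is still $\{e^{SA^\flat(z)}v\}$.

### 5.2 The exact problem

For $Y=(s,Y')$, let $L_{Y'}$ be $L$ with the wall $\kappa(T-Y')$. Define
$$\ell_Yu=\int G(X-Y)\,\phi(x)^*u\,dX,\qquad\mathcal T(z,Y)=(L_{Y'}-z,\ \ell_Y).$$

**Lemma 12.** For small $\delta$, $|z-z_*|\le2r_0$ and both weights, the operator
$$\mathcal T(z,0):e^{\gamma\langle S\rangle}\mathcal H^2\to e^{\gamma\langle S\rangle}L^2\oplus\mathbb C^m$$
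has a uniformly bounded inverse $(f,a)\mapsto\mathcal Rf+\mathcal Ua$. As $\delta\to0$, the matrix $(\partial_s\ell_Y)|_{Y=0}\,\mathcal U$ converges to a matrix conjugate to $A^\flat(z)$ by a valley-preserving map.

*Proof.* Let $\mathsf E=1_{\{|D_x|\le c\}}$ with $c$ small, and let $J\alpha=\phi\,\mathsf E\alpha$. Then $J^*J=\mathsf E$, and $J:L^2\to\mathcal H^2$ is uniformly bounded. Put
$$\mathsf R=\big((H_0-E_\star)/\delta-i\big)^{-1},\qquad\mathsf r=\big(\sigma(e)D_S+\sigma(n)D_T-i\big)^{-1}.$$
We first show that
$$\mathsf R=J\,\mathsf r\,J^*+O_{L^2\to\mathcal H^2}(\delta). \tag{5.2}$$
For $|\xi|\ge c$ in the Brillouin zone of $\Gamma$, $(H_0(\xi)-E_\star-i\delta)^{-1}$ is uniformly bounded. For $|\xi|\le c$, split off $\mathcal V_+\oplus\mathcal V_-$, as in [D, §4]. The complementary block is uniformly invertible, and the off-diagonal blocks are $O(|\xi|)$. The Schur complement is $\sigma(\xi)-i\delta+O(|\xi|^2)$.

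Since $\|(\sigma(\xi)-i\delta)^{-1}\|\lesssim(|\xi|+\delta)^{-1}$, the fibre resolvent equals $(\sigma(\xi)-i\delta)^{-1}\oplus0$ up to $O_{L^2\to H^2}(1)$. Multiplying by $\delta$ gives (5.2).

Conjugate $\mathcal T$ and $\mathcal T^\flat$ by the weight. They become $(\mathsf R^{-1}+\mathsf Q,\tilde\ell)$ and $(\mathsf r^{-1}+\mathsf q,\tilde\ell^\flat)$, where
$$\mathsf Q=i-z-2i\gamma\langle S\rangle'\,e\cdot D_x+\kappa W+O_{\mathcal H^2\to L^2}(\delta),\qquad\mathsf q=i-z-i\gamma\langle S\rangle'\sigma(e)+\kappa\sigma_W .$$

Let $g(x)$ be smooth and periodic with mean $\langle g\rangle$. Its Fourier series shows that $\|\mathsf E(g\alpha)-\langle g\rangle\alpha\|\lesssim\delta\|\alpha\|_{H^1}$, because only $X$-frequencies of $\alpha$ of size at least $c/\delta$ contribute. Likewise, the first and second $x$-derivatives of $\mathsf E\alpha$ are $O(\delta\|\alpha\|_{H^1})$. Hence, as operators on $H^1$,
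$$J^*\mathsf QJ=\mathsf q+O(\delta),\qquad\tilde\ell J=\tilde\ell^\flat+O(\delta). \tag{5.3}$$

Suppose $\mathcal Tu=(f,a)$, and put $\alpha=\mathsf rJ^*(f-\mathsf Qu)$. By (5.2) and (5.3), we have $u=J\alpha$ and $\mathcal T^\flat\alpha=(J^*f,a)$, up to errors $O(\delta)(\|f\|+\|u\|_{\mathcal H^2})$. Thus
$$u=J(\mathcal T^\flat)^{-1}(J^*f,a)+O_{\mathcal H^2}\big(\delta(\|f\|+\|u\|_{\mathcal H^2})\big). \tag{5.4}$$
This gives injectivity and the uniform bound.

Conversely, given $(f,a)$, put $\alpha=(\mathcal T^\flat)^{-1}(J^*f,a)$ and $u=\mathsf R(f-\mathsf QJ\alpha)$. Then $u-J\alpha$ is $O(\delta)(\|f\|+|a|)$ in $\mathcal H^2$. So
$$\mathcal Tu=\big(f+\mathsf Q(u-J\alpha),\ \tilde\ell u\big)=(f,a)+O(\delta)(\|f\|+|a|).$$
A Neumann series gives surjectivity.

The second formula in (5.3) also holds with $G$ replaced by $-\partial_SG$. By (5.4), the limit in the lemma is therefore $\mathsf NA^\flat\mathsf N^{-1}$, where $\mathsf Nv=\ell^\flat(e^{SA^\flat}v)$. ∎

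### 5.3 The system is nearly constant

The difference $\mathcal T(z,Y)-\mathcal T(z,0)$ is a smooth operator-valued function of $Y$ near $0$, with uniform bounds. Under (A) it is holomorphic. So the inverse has the same regularity on a fixed ball about $Y=0$.

Translation by $v\in\Lambda$ carries the problem at $Y$ to the problem at $Y+\delta(e\cdot v,n\cdot v)$. It multiplies the two valley components of $\ell_Y$ by $e^{\mp i\xi_\star\cdot v}$. These translations are $O(\delta)$-dense. Hence the inverse exists for all real $Y$, with uniform bounds when the weights are centred at $s$.

On $Y'=0$ this gives (C2), with $\mathcal H^2$ bounds. Property (C1) is clear. Property (C3) holds because $[L,\chi_j]$ is a first-order operator in $D_x$ with uniformly bounded coefficients supported in $j\le S\le j+1$.

The matrix $A(z,Y)=(\partial_s\ell_Y)\,\mathcal U(z,Y)$ is periodic. Its frequencies lie in $\Xi=\delta^{-1}\Gamma^*$, written in the frame $(e,n)$. Let $A_0(z)$ be its mean and $F_0=A-A_0$. By the covariance above, $A_0$ commutes with the valley phases, so it is valley-diagonal.

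Nonzero frequencies have length at least $c/\delta$. Under (A), $A$ is bounded on a fixed complex strip, so (A′) holds with $K_0=e^{c'/\delta}$. Under (S), all derivatives of $A$ are bounded, and $\Gamma^*\subset\frac13\Lambda^*$ gives the Diophantine condition. So (S′) holds with $K_0=\delta^{-l}$, for any fixed $l$ and small $\delta$. In both cases, Theorem 3 applies in the variable $(z-z_*)/r_0$.

## 6. Proof of Theorem 1

Finitely many intervals $[z_*-r_0,z_*+r_0]$ cover $[-\vartheta',\vartheta']$. It suffices to treat $L$ on one of them. Below, $E$ denotes an energy of $L$.

**(a)** This follows from §5.3, Lemma 11 and Theorem 3(1).

**(b)** Put $M_s(z)=\ell_s(L-z)^{-1}\ell_s^*$. By Lemma 11 and (3.3),
$$M_s(z)=\Pi(z,s)\,\mathsf C_1(z,s)-\mathsf C_2(z,s).$$
Here the $\mathsf C_i$ are bounded, holomorphic in $z$, and continuous and quasiperiodic in $s$. By Theorem 3(2), for a.e. $E$ the limit
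$$\rho(E,s)=\pi^{-1}\operatorname{Im}M_s(E+i0)\ge0$$
exists and is almost periodic in $s$.

Let $e^{2\gamma_0|S|}f\in L^2$. Apply $(L-z)^{-1}=\mathcal R_0+\mathcal U_0\ell_0(L-z)^{-1}$ at $\bar z$ to $\ell_0^*$, and take adjoints. This gives
$$\ell_0(L-z)^{-1}f=\big(\mathcal R_0(\bar z)\ell_0^*\big)^*f+M_0(z)\,\mathcal U_0(\bar z)^*f. \tag{6.1}$$
So $\langle f,(L-z)^{-1}f\rangle$ equals $\langle f,\mathcal U_0(z)M_0(z)\mathcal U_0(\bar z)^*f\rangle$ plus a function holomorphic across the real axis. Taking the jump shows that the spectral density of $f$ is
$$\big\langle\mathcal U_0(E)^*f,\ \rho(E,0)\,\mathcal U_0(E)^*f\big\rangle . \tag{6.2}$$
The same jump formula for $f=\ell_s^*v$ gives $\rho(E,s)=\Phi(s,0)\rho(E,0)\Phi(s,0)^*$ for all $s$.

Let $r=r(E)$ be the rank of $\rho$. Write $\rho(E,0)=\sum_{j\le r}v_jv_j^*$ and put $u_j=\mathcal U_0(E)v_j$. Then (6.2) is the completeness formula, up to the normalization of $x$ and $E$. Moreover $\rho(E,s)=\sum_j(\ell_su_j)(\ell_su_j)^*$.

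The nonzero eigenvalues of $\rho(E,s)$ are bounded away from zero. Suppose instead that the $r$-th one tends to zero along a sequence $s_i$. Pass to a subsequence so that $(A,\rho)(\cdot+s_i)$ converges uniformly to $(\tilde A,\tilde\rho)$. Then $\tilde\rho'=\tilde A\tilde\rho+\tilde\rho\tilde A^*$. The rank of $\tilde\rho$ is less than $r$ at $0$, hence everywhere. This contradicts $\rho(E,0)=\lim\tilde\rho(-s_i)$. Therefore
$$0<c\le|\ell_su_j|\le C\qquad(s\in\mathbb R). \tag{6.3}$$

Conjugation by $e^{c\langle T\rangle}$ changes $\mathcal T$ by $O(c)$ in norm. By a Neumann series and uniqueness, $e^{c\langle T\rangle}\mathcal U_s$ satisfies the same bounds as $\mathcal U_s$ for small $c$. Now $u_j=\mathcal U_s\ell_su_j$ for every $s$. So (6.3) and Sobolev embedding give $|u_j|\le Ce^{-c|T|}$. The lower bound on balls follows from (6.3), the boundedness of $u_j$, and the Gaussian decay of $G$.

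**(c)** Given $v\in\mathbb C^m$, let $f=[L,\chi_0]\,\mathcal U_0(z)v$. Apply (3.1) to $u=\chi_0\mathcal U_0(z)v$. By (C1), $\Phi(0,s)\ell_su$ tends to $0$ as $s\to-\infty$ and to $v$ as $s\to+\infty$. Hence $\int\Phi(0,s)b(s)ds=v$.

By Lemma 11, $\ell_0(L-z)^{-1}f$ then equals $\Pi(z,0)v$ plus a holomorphic function. Comparing jumps with (6.1), we get for a.e. $E$
$$r(E)\ge\operatorname{rank}\big(\Pi(E+i0,0)-\Pi(E-i0,0)\big).$$

By Lemma 12 and the smallness of $F_0$, (5.1) holds for $A_0$ at $z_*\pm ir_0$. By continuity it holds throughout the region of Theorem 3(3).

In the chiral case, the ranks of $\Pi$ in the two half-planes thus differ by $2$. So $r(E)\ge2$ almost everywhere.

In the valley case, the difference of the two projections $\pi^0$ in Theorem 3(3) has two diagonal blocks, each of trace $\pm1$. Its second singular value is therefore at least $1/m$. By Theorem 3(3), $r(E)\ge2$ outside a set of measure $O(1/K_0)$. The values of $K_0$ in §5.3 give the claim.

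**(d)** Let $\Omega_R=\{E:\sup_s\|\rho(E,s)\|\le R\}$. Let $\mathbf 1_j$ be the indicator of $\{j\le S\le j+1\}$. By (6.2) and $\mathcal U_0=\mathcal U_j\Phi(j,0)$, we have $\|\mathbf 1_j\,1_{J\cap\Omega_R}(L)\|^2\le CR|J|$ for every interval $J$.

Kato's smoothness theorem [RS, Theorem XIII.25] states that a bound $\|B\,1_J(L)\|^2\le b|J|$ for all intervals implies $\int\|Be^{-itL}\psi\|^2dt\le2\pi b\|\psi\|^2$. Thus, uniformly in $j$,
$$\int_{\mathbb R}\|\mathbf 1_j\,e^{-itL}1_{\Omega_R}(L)\psi\|^2dt\le CR\|\psi\|^2 .$$
The region $|e\cdot x|\le vt$ meets $O(vt+1)$ strips. So for $1_{\Omega_R}(L)\psi$, the limit superior in (d) is $O_\delta(Rv)$. By (a), $1_{\Omega_R}(L)\psi\to\psi$ as $R\to\infty$, for $\psi$ in the spectral subspace under consideration. This proves (d).

**(e)** Here $m=2$. Since $\epsilon_+=-\epsilon_-$, the projection $\Pi$ has rank one. By Theorem 3(4) and (6.3), $\ell_su_j$ is a combination of solutions $e^{i\lambda s}v(s,0)$. Only real $\lambda$ can occur, because $\ell_su_j$ is bounded.

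The corresponding solution of $(L-E)u=0$ equals $e^{i\lambda s}\,\mathcal U(E,(s,0))\,v(s,0)$ for every $s$. Taking $s=S$ gives
$$u(S,T)=e^{i\lambda S}\,\Psi_1((S,0),T),\qquad\Psi_1(Y,T)=\big(\mathcal U(E,Y)v(Y)\big)\big(Y+(0,T)\big).$$
By Sobolev embedding and translation covariance, $\Psi_1$ is continuous and periodic in $Y$ under the image of $\Gamma$. Since $(S,0)=X-(0,T)$, this is the asserted form. ∎
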